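\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kk}{{\bf k}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\aK}{\overline{K}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\dx}{\partial_x}
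\newcommand{\dy}{\partial_y}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Birational actions of the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-trivial homomorphism of abstract groups from the complex plane Cremona group to the group of birational transformations of a complex variety of any dimension is injective, and that it lowers degrees by at most a constant factor. We also classify the primitive actions in dimension at most $11$, up to finite covers. No continuity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

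The {\it plane Cremona group} $\Cr_2=\Bir(\p^2_\C)$ is the group of $\C$-automorphisms of the field $\C(x,y)$. By the theorem of Noether and Castelnuovo, it is generated by $\PGL_3(\C)$ and the involution $\sigma\colon(x,y)\mapsto(1/x,1/y)$. This article studies its actions on other varieties, that is, the homomorphisms of abstract groups $\rho\colon\Cr_2\to\Bir(X)$, where $X$ is an irreducible complex variety.

For $X=\p^2$ the answer is due to D\'eserti \cite{D1,D2}: a non-trivial endomorphism of $\Cr_2$ is inner up to a map $g\mapsto{}^\alpha g$ induced by a field endomorphism $\alpha$ of $\C$. In particular, it is injective. A theorem of Cantat \cite{Ca} reduces the case $\dim X\leq2$ to this one. Urech and Zimmermann \cite{UZ2} extended the description of automorphisms to Cremona groups of all ranks under a continuity assumption, and asked what remains true without continuity, surjectivity or injectivity. In higher rank there are non-trivial homomorphisms to $\Z/2\Z$ \cite{BLZ}, and in rank three there are non-standard automorphisms \cite{Zi}.

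If we keep rank two and let the dimension of $X$ grow, two difficulties appear. First, $\Cr_2$ has many normal subgroups \cite{CL}. The non-trivial ones are dense \cite{BZ}, but $\rho$ can be far from continuous. For instance, a derivation $\delta\colon\C\to\C(z)$ gives a ring homomorphism $a\mapsto a+\delta(a)\varepsilon$ to $\C(z)[\varepsilon]/(\varepsilon^2)$, and thus an action on $T\p^2\times\mathbb{A}^1$ in which even the translations can have unbounded degree. Second, there are actions that do not fibre over the plane, such as those found by Gizatullin \cite{Gi} on the spaces of conics, cubics and quartics.

Urech \cite{Ur} classified the actions on threefolds whose restriction to $\PGL_3(\C)$ is algebraic and non-trivial. He showed that these actions, and the action on conics, are faithful and satisfy a linear lower bound on degrees, and he asked how $\deg\rho(g)$ is related to $\deg g$ in general. We prove both properties in every dimension and for arbitrary $\rho$. For a projective variety $X\subset\p^n$, the {\it degree} of $\varphi\in\Bir(X)$ is the smallest degree of homogeneous polynomials defining it.

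\begin{theorem}\label{main:faithful}
Let $X$ be an irreducible complex projective variety and let $\rho\colon\Cr_2\to\Bir(X)$ be a non-trivial group homomorphism. Then $\rho$ is injective. Moreover, there exists $c>0$ such that $\deg\rho(g)\geq c\deg g$ for all $g\in\Cr_2$.
\end{theorem}

So no proper quotient of $\Cr_2$ acts non-trivially on a complex variety, and the first dynamical degree of $\rho(g)$ is at least that of $g$. The reason is that the standard plane lies at the boundary of a quotient of every action, just as the Veronese surface lies in the space of conics in \cite{Ur}.

\begin{theorem}\label{main:valuation}
Let $\rho$ be as in Theorem~\ref{main:faithful}, let $K_0\subset\C(X)$ be its field of invariants, and let $\Omega$ be an algebraic closure of $K_0$. There exist a $\Cr_2$-stable subfield $K'\subset\C(X)\otimes_{K_0}\Omega$, a $\Cr_2$-stable valuation ring $\Omega\subset V\subset K'$, and a $\Cr_2$-equivariant embedding of $\C(x,y)$ into the residue field of $V$ that maps $\C$ into $\Omega$.
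\end{theorem}

The main ingredient of the proof is a {\it spectral curve}. From $\rho$ alone we construct a ternary form that behaves like $\det(t-\mu\sX-\nu\sY)$ for a pair of matrices $(\sX,\sY)$. Its subleading coefficient gives two functions on which the affine vector fields act as they do on $x$ and $y$. We then degenerate by homotheties, in the spirit of the deformation arguments of \cite{BZ,UZ2}. The passage from $\rho$ to vector fields uses results of Regeta, Urech and van Santen \cite{RUvS}. As in the theory of Borel and Tits \cite{BT}, field embeddings appear as points of a finite-dimensional algebra.

The spectral curve also leads to a classification. Let $\cM_N$ be the variety of pairs of $N\times N$ matrices up to simultaneous conjugation, $\tau$ the involution of $\cM_N$ given by transposition, and $\cS_N$ the variety of pairs of symmetric matrices up to orthogonal conjugation. The group $\Cr_2$ acts on $\cS_N$ by \cite{Gi}, and on $\cM_N$ by a construction going back to Kontsevich (see \cite{Us} and Example~\ref{ex:matrices}). The varieties $\cS_2$ and $\cS_3$ are Gizatullin's spaces of conics and cubics.

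\begin{theorem}\label{main:small}
Let $\rho\colon\Cr_2\to\Bir(X)$ be a non-trivial group homomorphism without non-constant invariant rational functions, where $\dim X\leq 11$. Then there exist a field endomorphism $\alpha$ of $\C$, an integer $m\geq1$ and a dominant rational map $\pi\colon X\dashrightarrow\Sym^mY$ such that $\pi\circ\rho(g)={}^\alpha g\circ\pi$ for all $g\in\Cr_2$, where $Y$ is one of the varieties
\[
\p^2,\qquad \cS_2,\qquad \cS_3,\qquad \cM_3/\tau,
\]
of dimension $2$, $5$, $9$ and $10$ respectively.
\end{theorem}

If there are invariant functions, the theorem applies to the geometric generic fibre of the map that they define. An action is {\it primitive} if it admits no equivariant dominant rational map to a variety of smaller positive dimension. By Theorem~\ref{main:small} and Remark~\ref{rmk:primitive}, there are exactly nine non-trivial primitive actions in dimension at most $11$, up to generically finite covers and field endomorphisms. In particular, five is the smallest dimension of a non-trivial action that does not fibre over a symmetric power of the plane, and it is attained by the action on conics. We do not describe the fibres of $\pi$, and the classification in higher dimension remains open (see Remark~\ref{rmk:open}).

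\section{Unipotent elements}

From now on, $\rho\colon\Cr_2\to\Bir(X)$ is a non-trivial homomorphism and $K=\C(X)$. We write $\kk$ for the copy of $\C$ over which $\Cr_2$ is defined, because most of our maps will only be $\Q$-linear in it. A birational transformation $\varphi$ is identified with the field automorphism $(\varphi^{-1})^*$.

\subsection{Integrable derivations}

A derivation $\xi$ of a field $K$ of characteristic $0$ is {\it integrable} if the series $e^{t\xi}f\in K[[t]]$ belongs to $K(t)$ for all $f\in K$. The integrable vector fields on a variety are the generators of the rational actions of the additive group \cite{DL}. Setting $t=1$ gives an automorphism $e^\xi$, which determines $\xi$. Such automorphisms are called {\it unipotent}. A finite product of flows is an algebraic family. Hence an identity between such products that holds for all $t\in\Q^*$ holds identically and can be differentiated at $t=0$.

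A non-zero integrable vector field has a rational slice \cite{DL}. By L\"uroth's theorem, every non-zero integrable vector field on the plane is therefore conjugate to $\dy$ under $\Cr_2$. We call a vector field {\it elementary} if it is a $\kk$-multiple of one of
\[
\dx,\quad\dy,\quad x\dy,\quad y\dx,\quad S=x^2\dx+xy\dy,\quad S'=xy\dx+y^2\dy,\quad x^2\dx,\quad y^2\dy .
\]
The first six are the root vectors of the Lie algebra $\fp$ of $\PGL_3(\kk)$. The exponentials of the elementary vector fields generate a group containing $\PGL_3(\kk)$ and $\PGL_2(\kk)\times\PGL_2(\kk)$, so they generate $\Cr_2$. In particular, $\rho(e^{\dy})\neq 1$.

\subsection{Images of unipotent elements}

We use the following facts about the Zariski topology on $\Bir(X)$.

\begin{theorem}[{\cite[\S2, Theorem 3.3, Corollary 3.11]{RUvS}}]\label{thm:ruvs}
Let $G\subset\Bir(X)$ be a closed subgroup. Its identity component $G^\circ$ has countable index. If $G$ is connected and commutative, then $K_1=K^G$ is algebraically closed in $K$, and the closure of $G$ in the group of birational transformations of the geometric generic fibre $X_{\overline{K_1}}$ is a connected commutative algebraic group over $\overline{K_1}$.
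\end{theorem}

The countability argument in the next proof is modelled on the one in \cite{RUvS}.

\begin{lemma}\label{lem:unipotent}
The image under $\rho$ of a unipotent element is unipotent.
\end{lemma}

\begin{proof}
It suffices to treat $u_a=\rho(e^{a\dy})$ for $a\in\kk$. For $\lambda\in\kk^*$, the image $m_\lambda$ of a suitable scaling of $y$ satisfies $m_\lambda u_am_\lambda^{-1}=u_{\lambda a}$. Let $G$ be the closure of $U=\{u_a\mid a\in\kk\}$. The group $\{a\mid u_a\in G^\circ\}$ has countable index in $\kk$ and is stable under $\kk^*$, so $G$ is connected. Let $K_1$ and the algebraic group $\mathbb{G}$ be given by Theorem~\ref{thm:ruvs}. Then $\mathbb{G}$ is an extension of an abelian variety $B$ by the product of a torus $T$ and a vector group $W$. Let $B_0$ be the $\overline{K_1}/\C$-trace of $B$. Choose a finite extension $K_2/K_1$ over which all of this, including the action of $\mathbb G$, is defined and over which $T$ splits. As $\mathbb{G}$ acts faithfully, $U\subset\mathbb{G}(K_2)$.

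Each $m_\lambda$ preserves $K_1$ and extends to $K\otimes_{K_1}\overline{K_1}$. The group of all these extensions acts semi-linearly on $\mathbb{G}$ and fixes $\C$. It therefore acts on the complex abelian variety $B_0$ and on the character lattice of $T$. Both have countable automorphism groups, so an extension of some $m_\lambda$ with $\lambda\neq1$ acts trivially on both.

By the Lang--N\'eron theorem \cite{Co}, $B(K_2)/B_0(\C)$ is finitely generated. Since $U$ is divisible, its image in $B$ lies in $B_0(\C)$. Thus $u_a$ and $u_{\lambda a}$ have the same image for all $a$, and since $(\lambda-1)\kk=\kk$, we get $U\subset T\times W$. Likewise, $K_2^*/\C^*$ is free abelian, so the characters of $T$ take values in $\C^*$ on $U$, and the same argument gives $U\subset W$. Hence $u_a=e^\xi$ for a unique integrable derivation $\xi$ of $K\otimes_{K_1}\overline{K_1}$. By uniqueness $\xi$ is Galois invariant, so it restricts to an integrable derivation of $K$.
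\end{proof}

For an integrable vector field $\xi$ on the plane we define $\hat\xi\in\Der K$ by $\rho(e^\xi)=e^{\hat\xi}$. This is compatible with conjugation, and $\rho(e^{t\xi})=e^{t\hat\xi}$ for all $t\in\Q$.

\begin{lemma}\label{lem:hat}
On the Lie algebra of a unipotent algebraic subgroup of $\Cr_2$, the map $\xi\mapsto\hat\xi$ is $\Q$-linear and preserves brackets.
\end{lemma}

\begin{proof}
The Zassenhaus formula $e^{t(\xi+\eta)}=e^{t\xi}e^{t\eta}e^{t^2\zeta_2}e^{t^3\zeta_3}\cdots$ has finitely many factors. Applying $\rho$ for $t\in\Q$ and differentiating gives additivity. Now apply the map to the finite sum $\Ad(e^{t\xi})\eta=\eta+t[\xi,\eta]+\cdots$ and differentiate again.
\end{proof}

\section{A homomorphism of $\Cr_2$ can be differentiated}

In this section $a,a',a''$ denote elements of $\kk$, $f$ and $g$ elements of $\kk[x]$, and $p$ an element of $\kk[x]$ of degree at most $2$. Consider the Lie algebra of de Jonqui\`eres vector fields
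\[
\fj=\{p\,\dx+(f_0+f_1y+f_2y^2)\dy\mid f_i\in\kk[x],\ \deg p\leq2\},
\]
and its image $\fj'$ under the exchange of $x$ and $y$. Their intersection is $\fsl_2(\kk)\times\fsl_2(\kk)$. For $d=-1,0,1$, let $\fg_d$ be the space of vector fields whose coefficients are homogeneous of degree $d+1$, and put $\fg=\fg_{-1}+\fg_0+\fg_1$. Then $\fp\subset\fg\subset\fj+\fj'$.

\begin{proposition}\label{pro:differential}
There is a $\Q$-linear map $\rho_*\colon\fj+\fj'\to\Der K$ that preserves brackets on each of $\fj$, $\fj'$ and $\fp$. It satisfies $\rho_*(\xi)=\hat\xi$ if $\xi$ is elementary, and if $\xi$ is $f\dy$, $fy^2\dy$ or the image of one of these under the exchange of $x$ and $y$.
\end{proposition}

We will use the notation
\[
E(f)=\rho_*(f\dy),\qquad H(f)=\rho_*(fy\dy),\qquad F(f)=\rho_*(fy^2\dy),
\]
\[
L(p)=\rho_*(p\,\dx),\qquad A(p)=\rho_*(py\dx).
\]

\begin{proof}
Define $E(f)$, $F(f)$, $L(a)$ and $L(ax^2)$ by means of $\xi\mapsto\hat\xi$. For $n\in\Z$, the vector field $S_n=x^2\dx+nxy\dy$ is integrable, and $e^{tS_n}=d_t^ne^{tS_0}$, where $d_t$ fixes $x$ and sends $y$ to $y/(1-tx)$. Replace $t$ by $at$, apply $\rho$ and differentiate. This gives
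\[
\widehat{aS_n}=L(ax^2)+nH_a,\qquad\text{where } H_a=\widehat{aS_1}-\widehat{aS_0}
\]
is the derivative at $t=0$ of the family $\rho(d_{at})$, $t\in\Q$. If $n\geq\deg f$, then $aS_n$ and $f\dy$ are tangent to a unipotent group of automorphisms of the Hirzebruch surface $\mathbb{F}_n$, and $[aS_n,f\dy]=a(x^2f'-nxf)\dy$. Lemma~\ref{lem:hat}, applied for two large values of $n$, yields
\[
[L(ax^2),E(f)]=E(ax^2f'),\qquad [H_a,E(f)]=-E(axf).
\]
It also yields $[L(a),E(f)]=E(af')$ and $[E(f),E(g)]=0$.

For $t\in\Q^*$, the involution $w_t=e^{\dy/t}e^{ty^2\dy}e^{\dy/t}$ sends $y$ to $-1/(t^2y)$. It conjugates $S_n$ to $S_{-n}$, so $\rho(w_t)$ conjugates $H_a$ to $-H_a$. Since $\rho(w_1)$ exchanges $E$ and $F$, the above relations hold for $F$ as well, with the sign change $[H_a,F(f)]=F(axf)$. Moreover, $\Ad(e^{sE(1)})H_a=H_a+sE(ax)$, so the identity $\Ad(\rho(w_t))H_a=-H_a$ reads
\[
\Ad(e^{tF(1)})\bigl(E(ax)+tH_a\bigr)=E(ax)-tH_a .
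\]
Differentiating gives $[E(ax),F(1)]=2H_a$.

We now define $H(f)=\frac12[E(f),F(1)]$. Then $H(ax)=H_a$, and $[L(p),H(f)]=H(pf')$ for $p=a$ and $p=ax^2$. Observe that
\begin{equation}\label{eq:propagate}
\text{a $\Q$-subspace of $\kk[x]$ containing $\kk x$ and stable under $\dx$ and $x^2\dx$ is $\kk[x]$.}
\end{equation}
Taking brackets with $L(1)$ and $L(x^2)$, we deduce that $[H(f),E(g)]=-E(fg)$ and $[H(f),F(g)]=F(fg)$ for all $f$ and $g$.

Let $\mathcal{D}$ be the commutative group of maps $(x,y)\mapsto(x,r(x)y)$, where $r\in\kk(x)^*$. It contains the $d_t$, so $H_a$ commutes with $\rho(\mathcal D)$. It is normalised by the M\"obius transformations of $x$, so the derivations commuting with $\rho(\mathcal D)$ are stable under brackets with $L(1)$ and $L(x^2)$. By \eqref{eq:propagate}, every $H(g)$ commutes with $\rho(\mathcal D)$, hence with the $H_a$, and hence, by \eqref{eq:propagate} again, with every $H(f)$. Writing $F(g)=[H(g),F(1)]$, we obtain $[E(f),F(g)]=2H(fg)$ from the Jacobi identity.

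So $E$, $H$ and $F$ define a homomorphism on $\fsl_2(\kk[x])$. Exchanging $x$ and $y$ gives a homomorphism on $\fsl_2(\kk[y])$, whose restriction to $\fsl_2(\kk)$ defines $L(p)$ for all $p$. As $L(ax)=\frac12[L(a),L(x^2)]$, we obtain homomorphisms on $\fj$ and on $\fj'$ that agree on $\fj\cap\fj'$. This defines $\rho_*$, and $\rho_*(aS)=\widehat{aS}$ and $\rho_*(aS')=\widehat{aS'}$ by construction.

It remains to consider $\fp$. Lemma~\ref{lem:hat} applies to two root vectors that are not opposite. The Cartan subalgebra lies in $\fj\cap\fj'$, every root space lies in $\fj$ or $\fj'$, and we have $\dx,S\in\fj$ and $\dy,S'\in\fj'$. The last pair is $a'x\dy$ and $ay\dx=[\dx,aS']$, which the Jacobi identity reduces to the previous ones.
\end{proof}

\begin{lemma}\label{lem:mixed}
\leavevmode
\begin{enumerate}
\item There is a $\Q$-linear map $D\colon\kk[x]\to\Der K$ extending $L$ such that
\[[E(f),A(p)]=D(pf)-H(pf').\]
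\item For $\xi\in\fg_{-1}+\fg_0$ and $\eta\in\fg$ we have $[\rho_*(\xi),\rho_*(\eta)]=\rho_*[\xi,\eta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $B(p,f)=[E(f),A(p)]+H(pf')$. For $r=a''x^2$, Proposition~\ref{pro:differential} gives
\begin{equation}\label{eq:cov}
[L(r),B(p,f)]=B(rp'-r'p,f)+B(p,rf').
\end{equation}
We have to show that $B(ax^c,a'x^n)$ depends only on $aa'x^{c+n}$. It equals $L(aa'x^{c+n})$ if $n=0$, by a relation in $\fj'$, and if $(c,n)=(0,1)$, by a relation in $\fp$. The same holds for $(c,n)=(1,1)$, because $xy\dx=S'-y^2\dy$, and then for $(c,n)=(0,2)$, by \eqref{eq:cov} applied to $B(a,a'x)$.

Assume the claim for $c+n=d\geq2$, and put $b_c(a,a')=B(ax^c,a'x^{d+1-c})$. By \eqref{eq:cov}, the derivation
\[
(c-2)\,b_{c+1}(aa'',a')+(d-c)\,b_c(a,a'a'')
\]
is the same for $c=0,1,2$. Taking $a''=1$ gives $b_0=b_1=b_2$. Comparing $c=1$ with $c=2$ then gives $b_0(aa'',a')=b_0(a,a'a'')$, which completes the induction.

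(2) We may assume that $\xi$ and $\eta$ are monomial, and that they do not both lie in $\fj$ or both in $\fj'$. Up to exchanging $x$ and $y$, we then have $\xi=ay\dx$, and $\eta$ is a multiple of $x\dy$, $x^2\dy$ or $xy\dy$. The first two cases follow from (1), and the third from $xy\dy=S-x^2\dx$.
\end{proof}

\section{Every action of $\Cr_2$ has a spectral curve}

\subsection{The spectrum}

Let $\aK$ be an algebraic closure of $K$, to which all derivations extend uniquely, and let $\Lambda=\aK\otimes_\Q\kk[x]$. We extend $E,H,F,D$ to $\aK$-linear maps from $\Lambda$ to the finite-dimensional $\aK$-vector space $\Der_\C\aK$. If $\theta$ is a derivation of $\aK$, we write $\theta\cdot f$ for its action on the first factor of $f\in\Lambda$.

Let $J=\ker E\cap\ker H\cap\ker F$. Let $\fa$ and $\fb$ be the largest ideals of $\Lambda$ contained in $J$ and in $\ker E$, respectively. Then $\fa\subset\fb$, and $\fb\neq\Lambda$ since $E(1)\neq0$. For $f,g\in J$ we have
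\[
0=[H(g),E(f)]=-E(fg)+E(H(g)\cdot f)-H(E(f)\cdot g)=-E(fg),
\]
and similarly $H(fg)=F(fg)=0$. So $J\cdot J\subset J$. If $g_1,\dots,g_l$ span a complement of $J$, it follows that $\fa=\{f\in J\mid fg_1,\dots,fg_l\in J\}$. Hence $\fa$ and $\fb$ have finite codimension.

\begin{definition}
A {\it point} of an ideal of $\Lambda$ is a ring homomorphism $\chi\colon\kk[x]\to\aK$ whose $\aK$-linear extension vanishes on it. The {\it spectrum} of $\rho$ is the set of points of $\fb$.
\end{definition}

The spectrum is finite, non-empty and stable under the Galois group of $\aK/K$. For the action on pairs of matrices, the elements $\chi(x)$ are the eigenvalues of the first matrix.

\begin{lemma}\label{lem:spectrum}
For $\chi$ in the spectrum, $\xi\in\fj$, $f\in\kk[x]$ and $\deg p\leq2$ we have
\begin{equation}\label{eq:eigen}
\rho_*(\xi)\,\chi(f)=\chi(\xi f),\qquad A(p)\,\chi(x)=\chi(p)\,A(1)\chi(x).
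\end{equation}
Moreover, $\chi(\kk)$ is killed by $\rho_*(\fj+\fj')$.
\end{lemma}

\begin{proof}
A derivation of a $\Q$-algebra that preserves an ideal also preserves its minimal primes. Let $\xi\in\fj$. Taking the bracket of $\rho_*(\xi)$ with $E(h)=H(h)=F(h)=0$, for $h\in\fa$, shows that the derivation $\rho_*(\xi)\otimes1+1\otimes\xi$ of $\Lambda$ maps $\fa$ into $J$. By the Leibniz rule it maps $\fa$ into $\fa$. Applying it to $\chi(f)\otimes1-1\otimes f\in\ker\chi$ gives the first formula, for all points of $\fa$.

Now let $h\in\fb$. By Lemma~\ref{lem:mixed},
\begin{align*}
0=[A(p),E(h)]&=E(A(p)\cdot h)-D(ph)+H(ph'),\\
0=[A(1),E(ph)]&=E(p\,A(1)\cdot h)-D(ph)+H(ph')+H(p'h),\\
0=[F(1),E(p'h)]&=E(p'F(1)\cdot h)-2H(p'h).
\end{align*}
So the derivation $h\mapsto A(p)\cdot h-p\,A(1)\cdot h-\frac12p'F(1)\cdot h$ maps $\fb$ into $\ker E$, and therefore into $\fb$. Since $F(1)\chi(x)=0$, this gives the second formula.

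By the first formula, $\rho_*(\fj)$ kills $\chi(\kk)$. Let $\fa'\subset\aK\otimes\kk[y]$ be defined like $\fa$, with $x$ and $y$ exchanged. If $b\in\fa'\cap(\aK\otimes\kk)$, then $L(b)=0$, so $\chi(b)=L(b)\chi(x)=0$. As $\fa'$ has finite codimension, $\chi|_\kk$ extends to a point of $\fa'$. By symmetry, $\rho_*(\fj')$ kills $\chi(\kk)$.
\end{proof}

Let $\Omega\subset\aK$ be the common kernel of the derivations in $\rho_*(\fj+\fj')$. The field $\Omega\cap K$ is the field $K_0$ of invariants of $\rho$. It is algebraically closed in $K$, and $\Omega$ is its algebraic closure. So $\rho$ extends $\Omega$-linearly to $K\Omega=K\otimes_{K_0}\Omega$, and {\it from now on we write $K$ for this field}. We also fix an embedding $\alpha\colon\kk\to\Omega$ that is the restriction of a point of the spectrum, and denote by $\Sigma$ the set of all points of the spectrum that restrict to $\alpha$. An element $\chi\in\Sigma$ is determined by $\chi(x)$, and $\Sigma$ is stable under the Galois group of $\aK/K$.

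\subsection{The spectral curve}

The next proof uses the shock wave equation, as in algebraicity criteria of Abel type (compare \cite{Wo}).

\begin{proposition}\label{pro:curve}
There is a partition of $\Sigma$ into {\em blocks} with the following property. For a block $\{\chi_1,\dots,\chi_N\}$, with $x_i=\chi_i(x)$, there is an irreducible form $\Theta\in\aK[t,\mu,\nu]$ of degree $N$ such that
\[
\Theta(t,1,s)=\prod_{i=1}^N\bigl(t-e^{sA(1)}x_i\bigr).
\]
It satisfies $A(1)\Theta=\mu\,\partial_\nu\Theta$ and $E(x)\Theta=\nu\,\partial_\mu\Theta$. Every root $\eta$ of $\Theta(t,0,1)$ satisfies
\begin{equation}\label{eq:mirror}
\rho_*(\xi)\,\eta={}^\alpha(\xi y)(\eta),\qquad \rho_*(p(y)\,x\dy)\,\eta={}^\alpha p(\eta)\,E(x)\eta
\end{equation}
for all $\xi\in\fj'$ and $\deg p\leq2$.
\end{proposition}

\begin{proof}
The derivations $A(1)$ and $\rho_*(S')=A(x)+F(1)$ are integrable and commute. For $\chi\in\Sigma$ put
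\[
t_\chi(s,r)=e^{sA(1)+r\rho_*(S')}\chi(x)\in\aK[[s,r]].
\]
Since $\prod_{\chi\in\Sigma}(t-\chi(x))\in K[t]$, the polynomial $P=\prod_{\chi\in\Sigma}(t-t_\chi(s,r))$ has coefficients in $K(s,r)$, and $P|_{r=0}$ has coefficients in $K(s)$. By \eqref{eq:eigen} we have $\partial_rt_\chi=t_\chi\,\partial_st_\chi$. The unique formal solution of this equation with given restriction to $r=0$ satisfies
\begin{equation}\label{eq:shock}
t_\chi(s,r)=t_\chi\bigl(s+r\,t_\chi(s,r),0\bigr).
\end{equation}

Define the blocks by the irreducible factors of $P|_{r=0}$ over $\aK(s)$. For a block with $N$ elements, let $\theta(t,s)\in\aK[t,s]$ be the corresponding irreducible polynomial. It has degree $N$ in $t$, and some total degree $d\geq N$. The polynomial $\theta(t,s+rt)$ is irreducible over $\aK(r)$ and has degree $d$ in $t$. By \eqref{eq:shock} it has a root in common with $P$, so it divides $P$ in $\aK(s,r)[t]$. It therefore vanishes at $t_\chi(s,r)$ for $d$ different $\chi$. Setting $r=0$, we see that all these $\chi$ belong to the block. Hence $d=N$, we can take $\theta$ monic in $t$, and $\Theta$ is its homogenisation.

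Let $e_j$ be the $j$-th elementary symmetric function of $x_1,\dots,x_N$. We have shown that $A(1)^{j+1}e_j=0$, and that the coefficient of $t^{N-j}$ in $\Theta$ is
\[
(-1)^j\sum_{l=0}^j\mu^{j-l}\nu^lA(1)^le_j/l!\,.
\]
This gives the formula for $A(1)\Theta$. The derivations $E(x)$ and $A(1)$ generate a representation of $\fsl_2$, and by \eqref{eq:eigen} the element $e_j$ is killed by $E(x)$ and has weight $j$ for $[E(x),A(1)]=L(x)-H(1)$. Thus $E(x)A(1)^le_j=l(j-l+1)A(1)^{l-1}e_j$, which gives the formula for $E(x)\Theta$.

The element $w=e^{y\dx}e^{-x\dy}e^{y\dx}$ sends $x$ to $y$ and $y$ to $-x$. The product $\Theta_\Sigma$ of the forms of all the blocks has coefficients in $K$, and by the two formulas $\rho(w)$ maps $\Theta_\Sigma(t,1,0)$ to $\Theta_\Sigma(t,0,1)$. So $\eta$ is the image of some $\chi(x)$ under an extension of $\rho(w)$ to $\aK$. On $\fj+\fj'$ we have $\Ad(\rho(w))\circ\rho_*=\rho_*\circ\Ad(w)$, since this holds on the generators listed in Proposition~\ref{pro:differential}. Conjugating \eqref{eq:eigen} gives \eqref{eq:mirror}.
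\end{proof}

\section{Proofs of Theorem~\ref{main:faithful} and Theorem~\ref{main:valuation}}

The following variant of Fatou's lemma takes us back from derivations to the group.

\begin{lemma}\label{lem:fatou}
Let $v$ be a discrete or trivial valuation on a field $K'$, whose valuation ring $V$ contains $\Q$. Let $\xi$ be an integrable derivation of $K'$ such that $v(\xi f)\geq v(f)$ for all $f$. Then the induced derivation $\bar\xi$ of the residue field is integrable, and $e^\xi$ preserves $V$ and induces $e^{\bar\xi}$.
\end{lemma}

\begin{proof}
Let $f\in V$ and write $e^{t\xi}f=P/Q$ with $P,Q\in K'[t]$ coprime and $Q(0)=1$. This series lies in $V[[t]]$, so it converges at every element of positive valuation in a complete extension of $K'$. If such an element were a root of $Q$, it would be a root of $P$. So the inverses of the roots of $Q$ are integral, and $P,Q\in V[t]$.

The derivation $\theta=\xi-\partial_t$ kills $P/Q$. Hence $Q$ divides $\theta Q$, and so $\theta Q=cQ$ with $c=-Q'(0)\in V$. If the reduction $\bar Q$ vanished at $t=1$ to order $n\geq1$, then $(\bar\xi-\partial_t)\bar Q$ would vanish to order exactly $n-1$, which is impossible. So $e^\xi f=P(1)/Q(1)$ lies in $V$, and its residue is the value at $t=1$ of $\bar P/\bar Q=e^{t\bar\xi}\bar f$. The same applies to $-\xi$.
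\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:valuation}]
Put $u_1=|\Sigma|^{-1}\sum_{\chi\in\Sigma}\chi(x)\in K$ and $u_2=A(1)u_1$. By Proposition~\ref{pro:curve}, $A(1)u_2=0$. For $\xi\in\fg_{-1}+\fg_0$, the derivation $\rho_*(\xi)$ acts on $1,u_1,u_2$ as ${}^\alpha\xi$ acts on $1,x,y$. Indeed, for $u_1$ this follows from \eqref{eq:eigen}, and for $u_2$ from
\[
\rho_*(\xi)u_2=A(1)\rho_*(\xi)u_1+\rho_*[\xi,y\dx]\,u_1 .
\]
Let $M_0=\Omega$ and $M_1=\Omega u_1+\Omega u_2$, and for $n\geq1$ let $M_{n+1}$ be the $\Omega$-span of $\rho_*(\fg_1)M_n$. By Lemma~\ref{lem:mixed}(2) and induction, $\rho_*(\fg_d)M_n\subset M_{n+d}$, and $\rho_*(x\dx+y\dy)$ acts on $M_n$ as multiplication by $n$. The $\Omega$-algebra $R\subset K$ generated by the $M_n$ is therefore graded by the eigenvalues of this derivation. We have $R=\bigoplus_{n\geq0}R_n$ with $R_0=\Omega$, and $\rho_*(\fg_d)$ acts on $R$ by derivations of degree $d$.

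Let $K'$ be the fraction field of $R$. Since $K(t)\cap K'[[t]]\subset K'(t)$, the derivation $\hat\xi$ is integrable on $K'$ for every elementary $\xi$. So $K'$ is stable under $\Cr_2$.

We now take the order of vanishing at a generic translate of the vertex of this cone. Choose a $\Q$-basis $(\tau_\beta)$ of $\fg_{-1}$ containing $\dx$ and $\dy$, and a variable $s_\beta$ for each $\beta$. Let $R[[s]]$ be the ring of all formal sums of monomials in these variables. It is a domain, as one sees by setting all but finitely many variables equal to zero. The $\hat\tau_\beta$ commute and lower degrees by one, so
\[
\Pi=\exp\Bigl(\sum_\beta s_\beta\hat\tau_\beta\Bigr)\colon R\to R[[s]]
\]
is an injective ring homomorphism, and $\Pi(r)$ is a finite sum of terms $\Pi_j(r)\in R_j[[s]]$. Let $v(r)$ be the smallest $j$ with $\Pi_j(r)\neq0$. This defines a valuation on $K'$. Let $V$ be its ring. Its residue field $\kappa$ embeds into the fraction field of $R[[s]]$, the residue of $r/r'\in V$ being $\Pi_j(r)/\Pi_j(r')$ with $j=v(r')$.

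We have $v(r)\geq j$ if and only if $\omega r\in R_{\geq j}$ for every product $\omega$ of elements of $\rho_*(\fg_{-1})$, including the empty product. For $\xi\in\fg$, Lemma~\ref{lem:mixed}(2) expresses $\omega\rho_*(\xi)$ as a sum of such products $\omega'$ and of terms $\rho_*(\xi')\omega'$ with $\xi'\in\fg_0+\fg_1$. Hence $v(\rho_*(\xi)r)\geq v(r)$ for all $r\in R$, and so for all $r\in K'$. By Lemma~\ref{lem:fatou}, $\Cr_2$ preserves $V$.

The residues of $u_1$ and $u_2$ are the independent linear forms
\[
\ell_1=\sum_\beta\alpha(\tau_\beta x)s_\beta,\qquad \ell_2=\sum_\beta\alpha(\tau_\beta y)s_\beta .
\]
Define $\iota\colon\kk(x,y)\to\kappa$ by $\iota(f)={}^\alpha f(\ell_1,\ell_2)$. For $\xi\in\fg_d$ and $\tau_0,\dots,\tau_d\in\fg_{-1}$ we have, since the $\hat\tau_iu_1$ are constants,
\[
\hat\tau_0\cdots\hat\tau_d\,\rho_*(\xi)u_1=\rho_*[\tau_0,[\dots,[\tau_d,\xi]]]\,u_1=\alpha(\tau_0\cdots\tau_d\,\xi x).
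\]
By Taylor's formula, $\Pi_0(\rho_*(\xi)u_1)=\iota(\xi x)$. In the same way, $\Pi_0(\rho_*(\xi)u_2)=\iota(\xi y)$. Thus $\iota$ intertwines $\xi$ with the derivation of $\kappa$ induced by $\rho_*(\xi)$. By Lemma~\ref{lem:fatou}, $\iota$ is equivariant for $e^\xi$ whenever $\xi$ is elementary, and these elements generate $\Cr_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:faithful}]
We keep the above notation. The residues of $\rho(g)^*u_1$ and $\rho(g)^*u_2$ are $\iota(g^*x)$ and $\iota(g^*y)$. So $\rho(g)$ determines $g$, and $\rho$ is injective.

Fix finitely many generators over $\Omega$ of $K$ and of $K'$, the latter in $R$. In either field, define the {\it height} of an element as the smallest $d$ such that it is a quotient of two polynomials of degree at most $d$ in the generators. For $f\in K'$, the height in $K'$ is at most a constant times the height in $K$. To see this, choose a basis $(b_j)$ of $K$ over a purely transcendental extension $K'(z_1,\dots,z_l)$ over which it is finite. After multiplication by the $d$-th power of a fixed denominator, a polynomial of degree at most $d$ in the generators of $K$ is a combination of the elements $z^nb_j$, whose coefficients are polynomials of degree $O(d)$ in the generators of $K'$. If $f=r/r'$, it then suffices to compare coefficients in $r=fr'$.

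Let $d=\deg\rho(g)$. The height of $\rho(g)^*u_1$ in $K$ is $O(d)$. So there is a constant $C$, independent of $g$, such that $\rho(g)^*u_1=r/r'$ with $r,r'\in R_{\leq Cd}$. For $j=v(r')$ we get
\[
\Pi_j(r)=\Pi_j(r')\cdot{}^\alpha(g^*x)(\ell_1,\ell_2),
\]
where $\Pi_j(r)$ and $\Pi_j(r')$ have degree at most $Cd$ in the $s_\beta$. Set all but finitely many variables equal to zero, keeping $\Pi_j(r')$ non-zero and $\ell_1,\ell_2$ independent. We find that the numerator and the denominator of $g^*x$ have degree at most $Cd$. The same holds for $g^*y$, after enlarging $C$, and so $\deg g\leq2C\deg\rho(g)$.
\end{proof}

\section{Actions in small dimension}

We first recall the models that appear in Theorem~\ref{main:small}.

\begin{example}\label{ex:matrices}
Birationally, $\cM_N$ is the variety of triples of $N\times N$ matrices up to left and right multiplication by $\GL_N$, the pair $(\sX,\sY)$ corresponding to $(\sX,\sY,1)$. Let $\PGL_3$ act by linear combinations of the three matrices, and let $\sigma$ invert each of them. By \cite{UZ1}, the defining relations of $\Cr_2$ are those of $\PGL_3$ together with the following: $\sigma$ is an involution, it commutes with the permutation matrices, it inverts the diagonal matrices, and $(\sigma h)^3=1$, where $h(x,y)=(1-x,1-y)$. The first three are clear on triples. The last is clear on pairs, since $\sigma$ and $h$ act by M\"obius transformations of $\sX$ and $\sY$. So $\Cr_2$ acts on $\cM_N$, and on $\cM_N/\tau$. Triples of symmetric matrices up to congruence give the action on $\cS_N$. In each case $\PGL_2\times\PGL_2$, which is generated by the translations and their conjugates by $\sigma$, acts by M\"obius transformations of $\sX$ and $\sY$.
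\end{example}

We return to an arbitrary $\rho$, and fix a block $\{\chi_1,\dots,\chi_N\}$ with its form $\Theta$. The next lemma constructs substitutes for the principal minors of $\sY$ in an eigenbasis of $\sX$. For actual matrices, the action of $\SL_2^N$ on principal minors is well known (see \cite{HS}).

\begin{lemma}\label{lem:minors}
There are elements $q_I\in\aK$, for $I\subset\{1,\dots,N\}$, with $q_\emptyset=1$ and $q_i=A(1)x_i$, such that
\begin{equation}\label{eq:theta}
\Theta=\sum_I(-\nu)^{|I|}q_I\prod_{i\notin I}(t-\mu x_i)
\end{equation}
and
\begin{equation}\label{eq:minors}
\begin{gathered}
L(p)q_I=0,\qquad E(f)q_I=\sum_{i\in I}\chi_i(f)q_{I\setminus i},\qquad H(f)q_I=\sum_{i\in I}\chi_i(f)q_I,\\
F(f)q_I=\sum_{i=1}^N\chi_i(f)q_iq_I-\sum_{i\notin I}\chi_i(f)q_{I\cup i}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Put $q_i=A(1)x_i$, $T_0(f)=\sum\chi_i(f)$ and $T_1(f)=\sum\chi_i(f)q_i$. Let $\eta_1,\dots,\eta_N$ be the roots of $\Theta(t,0,1)$, let $\Delta$ be their product, and let $b=\sum\eta_j=\sum q_i$. By \eqref{eq:mirror}, $L(p)\eta_j=0$ and $E(1)\eta_j=1$, so $\Delta\neq0$. By \eqref{eq:eigen}, $L(p)q_i=A(1)\chi_i(p)-A(p')x_i=0$. We claim that for all $f\in\kk[x]$,
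\[
H(f)\eta_j=\eta_jE(f)\eta_j,\quad F(f)\eta_j=\eta_j^2E(f)\eta_j,\quad E(f)b=T_0(f),\quad H(f)b=T_1(f).
\]
For $f=ax$, the first three identities follow from Proposition~\ref{pro:curve}, and the fourth from $[H(ax),A(1)]=A(ax)-F(a)$. We obtain the general case by applying $L(1)$ and $L(x^2)$ and using \eqref{eq:propagate}.

It follows that $H(f)\Delta=T_0(f)\Delta$ and $F(f)\Delta=T_1(f)\Delta$. Evaluating $[E(g),H(f)]$ on $b$, and $[H(g),F(f)]$ and $[F(g),F(f)]$ on $\Delta$, we find
\[
E(g)T_1(f)=T_0(fg),\qquad H(g)T_1(f)=T_1(fg),\qquad F(g)T_1(f)=F(f)T_1(g).
\]
Hence the operators
\[
E(f),\qquad \tilde H(f)=H(f)-\tfrac12T_0(f),\qquad \tilde F(f)=F(f)-T_1(f)
\]
on $\aK$ again satisfy the relations of $\fsl_2(\kk[x])$. They are linear over $\Omega_1=\Omega(x_1,\dots,x_N)$, so we may let $f$ range over $\Omega_1\otimes_\Q\kk[x]$. The map $(\chi_1,\dots,\chi_N)$ from this ring to $\Omega_1^N$ is surjective, and for $f$ in its kernel the three operators kill $1\in\aK$. Therefore the module generated by $1$ is a module over $\fsl_2(\Omega_1)^N$. Denote the generators of the $i$-th factor by $E_i,H_i,F_i$. Then $E_i1=0$ and $H_i1=-\frac12$.

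Since $F(1)\eta_j=\eta_j^2$, the elementary symmetric functions of the $\eta_j$ satisfy $\tilde F(1)e_n(\eta)=-(n+1)e_{n+1}(\eta)$. In particular $(\sum F_i)^{N+1}1=0$, and separating weights gives $F_i^{N+1}1=0$. So our highest weight module is finite-dimensional. It is thus the tensor product of the $N$ two-dimensional representations, with basis
\[
q_I=\prod_{i\in I}(-F_i)\cdot1 .
\]
This gives the formulas for $E$, $H$ and $F$ in \eqref{eq:minors}. Applying $L(p)$ to the formula for $F$ shows, by induction on $|I|$, that $L(p)q_I=0$. Finally, $e_n(\eta)=\sum_{|I|=n}q_I$, which is \eqref{eq:theta} for $\mu=0$. The general case follows from $\Theta(t,\mu,1)=e^{\mu E(x)}\Theta(t,0,1)$.
\end{proof}

For $i\neq j$ we put $c_{ij}=q_iq_j-q_{ij}$. By \eqref{eq:minors},
\begin{equation}\label{eq:cij}
E(f)q_i=\chi_i(f),\qquad E(f)c_{ij}=0,\qquad H(f)c_{ij}=(\chi_i(f)+\chi_j(f))\,c_{ij}.
\end{equation}

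\begin{lemma}\label{lem:dimension}
The $x_i$ are algebraically independent over $\Omega$. The field generated by the $x_i$ and the $q_I$ has transcendence degree $2$ over $\Omega$ if $N=1$, $5$ if $N=2$, and at least $3N$ if $N\geq3$.
\end{lemma}

\begin{proof}
We have $[E(f),A(1)]x_i=\chi_i(f)$. Since the $x_i$ are distinct, the first statement follows from the Vandermonde determinant.

Next we show that $c_{ij}\neq0$. Put $Q(s)=\sum_Iq_I\prod_{l\in I}s_l$ and $\Gamma=\partial_iQ\,\partial_jQ-Q\,\partial_i\partial_jQ$, where $\partial_l=\partial/\partial s_l$. Then $\Gamma(0)=c_{ij}$. By \eqref{eq:minors} we have $F(f)Q=\sum_l\chi_l(f)(q_l-\partial_l)Q$, and so
\[
F(f)\Gamma=\sum_l\chi_l(f)(2q_l-\partial_l)\Gamma .
\]
If $c_{ij}=0$, then all the coefficients of $\Gamma$ vanish, by induction on their degree. Write $Q=Q_{11}s_is_j+Q_{10}s_i+Q_{01}s_j+Q_{00}$. The equation $\Gamma=0$ says that $Q_{11}Q_{00}=Q_{10}Q_{01}$. By unique factorisation, $Q$ is the product of a polynomial not involving $s_j$ and one not involving $s_i$. As $Q$ has degree at most one in each variable, the two factors involve disjoint sets of variables. Then $\Theta$ is reducible by \eqref{eq:theta}, a contradiction.

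The derivations $E(f)$ and $H(f)$ kill the $x_i$. By \eqref{eq:cij}, the matrix of their values on the $q_i$ and the $c_{ij}$ has rank $N$ plus the rank of the linear map $(h_i)\mapsto(h_i+h_j)_{i<j}$. The latter is $0$ for $N=1$, $1$ for $N=2$ and $N$ for $N\geq3$.
\end{proof}

\begin{lemma}\label{lem:phi}
The element $\phi=\sum_{i<j}(x_i-x_j)^2c_{ij}$ is killed by $A(1)$.
\end{lemma}

\begin{proof}
Let $b=\sum q_i$. By \eqref{eq:minors}, $\phi=F(x^2)b-F(x)H(x)b$. Moreover, $F(x)=[H(x),F(1)]$ and $F(x^2)=[L(x^2),F(x)]$. So $\phi$ lies in the $\Q$-span of the elements $\rho_*(\xi_1)\rho_*(\xi_2)\rho_*(\xi_3)u$, where $u\in\{\sum x_i,\,b\}$ and the $\xi_l\in\fg_1$ have rational coefficients. By Lemma~\ref{lem:mixed}(2) and Proposition~\ref{pro:curve}, this span is a finite-dimensional representation of the algebra $\fsl_2$ generated by $E(x)$ and $A(1)$. Now $E(x)\phi=0$ and $L(x)\phi=H(1)\phi=2\phi$. So $\phi$ is a highest weight vector of weight zero, and hence invariant.
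\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:small}]
Here $\Omega=\C$. Choose a block. By Lemma~\ref{lem:dimension}, it has $N\leq3$ elements.

Let $\cU_N$ be the variety with coordinates $x_1,\dots,x_N$ and $(q_I)_{I\neq\emptyset}$, where the $x_i$ are distinct, divided by the symmetric group. It has dimension $2$, $5$ or $10$. The coefficients of the form \eqref{eq:theta}, together with $\phi$ if $N=3$, identify $\cU_N$ with an open subset of an affine space. Indeed, $\Theta$ determines the $x_i$, the $q_i$ and $q_{\{1,\dots,N\}}$. For $N=3$, the pair $(\Theta,\phi)$ also determines
\[
\sum q_{ij},\qquad \sum x_lq_{ij},\qquad \sum(x_i-x_j)^2q_{ij},\qquad\text{where }\{i,j,l\}=\{1,2,3\},
\]
and the determinant of this linear system is $\pm3\prod_{i<j}(x_i-x_j)$.

To each of the six vector fields
\begin{equation}\label{eq:six}
\dx,\quad x^2\dx,\quad\dy,\quad y^2\dy,\quad x\dy,\quad y\dx
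\end{equation}
we attach a regular vector field on $\cU_N$ that does not depend on $\rho$. For the first five it is given by \eqref{eq:eigen} and \eqref{eq:minors}, and for the last by $\Theta\mapsto\mu\,\partial_\nu\Theta$ and $\phi\mapsto0$. The block defines a point $z\in\cU_N(\aK)$. For $\xi$ in \eqref{eq:six}, the derivation $\rho_*(a\xi)$ acts on the coordinates of $z$ as $\alpha(a)$ times the corresponding vector field. For $\xi=y\dx$ this follows from Proposition~\ref{pro:curve}, Lemma~\ref{lem:phi} and the relation $A(a)=[H(a),A(1)]$.

Now map $\cM_N$ to $\cU_N$ by taking the eigenvalues of $\sX$ and the principal minors of $\sY$ in an eigenbasis of $\sX$. The flows of \eqref{eq:six} on $\cM_N$ induce the same vector fields on $\cU_N$. This is clear for $\dx$, $x^2\dx$, $\dy$ and $x\dy$. For $y^2\dy$, the substitution $\sY\mapsto\sY(1-t\sY)^{-1}$ transforms $Q(s)=\det(1+\operatorname{diag}(s)\sY)$ into $Q(s_1-t,\dots,s_N-t)/Q(-t,\dots,-t)$. For $y\dx$, we use that $\Theta=\det(t-\mu\sX-\nu\sY)$ and $\phi=-\frac12\operatorname{tr}([\sX,\sY]^2)$.

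For $N\leq3$, the principal minors of a general matrix $\sY$ determine its diagonal entries, the products $\sY_{ij}\sY_{ji}$ and, if $N=3$, the unordered pair $\{\sY_{12}\sY_{23}\sY_{31},\sY_{21}\sY_{32}\sY_{13}\}$. So they determine $\sY$ up to diagonal conjugation and transposition. It follows that $\cU_1$, $\cU_2$ and $\cU_3$ are birational to $\p^2$, $\cS_2$ and $\cM_3/\tau$, and that $\cS_3$ maps birationally onto a hypersurface of $\cU_3$.

Let $Y\subset\cU_N$ be the Zariski closure of $z$. By Lemma~\ref{lem:dimension}, either $Y=\cU_N$, or $N=3$ and $Y$ is a hypersurface on which the $x_i$ are independent. In the second case, \eqref{eq:minors} shows that for general $(x_1,x_2,x_3)$ the closure of the fibre of $Y$ is an $\SL_2^3$-stable hypersurface of $\p(\C^2\otimes\C^2\otimes\C^2)$. There is only one such hypersurface: the complement of the open orbit is the irreducible quartic defined by Cayley's hyperdeterminant \cite[Chapter~14]{GKZ}. The same reasoning applies to the image of $\cS_3$, so $Y$ is birational to $\cS_3$. In all cases $Y$ is one of the four varieties of the theorem, and $\SL_2^N$ has a dense orbit on the general fibre of $Y$ over the $x_i$.

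Let $z_1,\dots,z_m\in Y(\aK)$ be the conjugates of $z$ over $K$. They come from $m$ different blocks, so the corresponding $mN$ elements $x_i$ are distinct. As in Lemma~\ref{lem:dimension}, these are algebraically independent. By interpolation, the derivations $E(f)$, $H(f)$ and $F(f)$ act independently on the $m$ blocks, and they span the tangent space of the product of the $m$ fibres. So $(z_1,\dots,z_m)$ is a generic point of $Y^m$, and it defines a dominant rational map $\pi\colon X\dashrightarrow\Sym^mY$.

Let $g\in\Cr_2$ act on $\Sym^mY$ as ${}^\alpha g$. We have seen that $\pi^*$ intertwines the derivations attached by the two actions to the multiples of the vector fields \eqref{eq:six}. Since $aS=ax^2\dx+\frac12[ax\dy,y^2\dy]$ and $aS'=[y\dx,aS]$, Proposition~\ref{pro:differential} shows that the same is true for all elementary vector fields. Hence $\pi^*$ intertwines their exponentials, which generate $\Cr_2$.
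\end{proof}

\begin{remark}\label{rmk:primitive}
The actions on the varieties $\Sym^mY$ are primitive. Their vector fields span the tangent space at a general point, so $\Cr_2$ acts non-trivially on every stable subfield $K'\supsetneq\C$. The spectrum of $K'$ is a non-empty Galois stable subset of the spectrum of $\Sym^mY$. The latter consists of the $mN$ eigenvalues, which are all conjugate. So the $x_i$ are algebraic over $K'$, and by Lemma~\ref{lem:minors} so are the $q_I$.

The two actions on the variety of singular conics considered in \cite{Ur} illustrate the two possibilities in dimension four. The first is $\Sym^2\p^2$. The second maps equivariantly to $\p^2$ by sending a conic to its singular point; in particular it is not primitive, contrary to a statement in the arXiv version of \cite{Ur}.
\end{remark}

\begin{remark}\label{rmk:open}
The bound on $\dim X$ was only used to find a block with at most three elements. In any dimension, the conclusion of Theorem~\ref{main:small} holds as soon as the spectral curve has a component of degree at most $3$, and a component of degree $N\geq3$ forces $\dim X\geq3N$. Components of every degree occur, by Example~\ref{ex:matrices}. Moreover, $\Cr_2$ acts on moduli spaces of vector bundles with $c_1=0$ on the plane \cite{Ar}. We do not know whether every primitive action comes from configurations of points or from moduli of principal bundles.
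\end{remark}

\end{document}
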